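\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{problem}{PROBLEM}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lem}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{remark}[thm]{REMARK}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\ub}{\bar u}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title[Global stabilization of the Navier--Stokes equations]{$F$-equivalence and global stabilization of the Navier--Stokes equations by a localized stationary feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

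\begin{abstract}
We consider the global stabilization problem for the Navier--Stokes equations on the torus of dimension two or three: can a force supported in an arbitrary open set, and depending only on the current velocity field, make a given steady state attract every solution? The known feedback laws are local, or need actuators spread over essentially the whole domain. We give a positive answer for every viscosity and every smooth steady state. The feedback is smooth and independent of time, the closed loop is globally well-posed in $H^1$, including in dimension three, and the decay rate is arbitrary. Moreover all solutions, however large, enter a prescribed neighbourhood of the steady state within a prescribed time. The proof rests on two $F$-equivalences. The first one places a dynamic controller inside the velocity field. The second one removes a fast stirring flow from the equation exactly. As a consequence we obtain the small-time global stabilization of the fluid to rest by a time-periodic feedback.
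\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\in\{2,3\}$, let $\omega$ be a nonempty open subset of $\T^d=\R^d/(2\pi\Z)^d$, and consider the control system
\begin{equation}\label{eq:NS}
\partial_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla q=h+f,\qquad \dv u=0 .
\end{equation}
Here $u$ is the velocity, $q$ is the pressure, $\nu>0$ is the viscosity, $h$ is a smooth force independent of time, and the control $f$ vanishes outside $\omega$. Let $\ub$ be a smooth steady solution with $f=0$. At small viscosity $\ub$ can be unstable and can coexist with many other invariant sets. For $d=3$ the control must in addition rule out singularities. The question we address is the following.

\begin{problem}\label{pb:1}
Is there a continuous map $\K$, with values in the fields supported in $\omega$, such that \eqref{eq:NS} with $f(t)=\K(u(t))$ is globally well-posed and $\ub$ is globally exponentially stable?
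\end{problem}

\noindent ``Globally'' means that the size of $u(0)-\ub$ is not restricted. Such a feedback is called \emph{stationary}, because it has no access to the time or to the past of the solution.

The local version of this problem is well understood, thanks to Fursikov \cite{Fu}, Barbu and Triggiani \cite{BTr}, Raymond \cite{Ra}, Badra and Takahashi \cite{BaTa} and others. Xiang \cite{Xi} obtained local stabilization to rest in small time in dimension two, with a time-varying feedback. These results start from the linearized equation, and they apply in a neighbourhood of $\ub$. Feedback laws based on a global energy estimate exist when the actuators fill the domain \cite{AOT}, or when the complement of $\omega$ is thin \cite{BL}.

On the other hand, \eqref{eq:NS} is globally \emph{controllable} from any $\omega$. This was proved by Coron and Fursikov \cite{CF} and by Fursikov and Imanuvilov \cite{FI}, using Coron's return method \cite{Co96}. See \cite{CMS} for slip walls and \cite{NR} for finitely many actuators. One can therefore apply an open-loop control and then switch to a local feedback. But this needs a clock and a record of the initial state, so it does not define a function of $u(t)$. Even in finite dimension, a global and a local controller cannot always be merged into one continuous law \cite{Pr}.

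The closest global feedback results concern other equations. Coron \cite{Co99} and Glass \cite{Gl} stabilized the two-dimensional Euler equation to rest by stationary boundary feedbacks, which flush the domain with a strength adapted to the size of the vorticity. Coron and Xiang \cite{CX} stabilized the viscous Burgers equation globally and in small time by a time-periodic feedback. For \eqref{eq:NS} with a small control region, to the best of our knowledge, Problem \ref{pb:1} has remained open in both dimensions, even if the continuous feedback is allowed to depend on time. So has the analogue of \cite{CX}.

Our approach is that of \emph{$F$-equivalence}, in which the unknown is a pair made of a feedback and a change of variables.

\begin{problem}\label{pb:2}
Given a target system, find a feedback $\K$ and an invertible transformation which maps the solutions of \eqref{eq:NS} with $f=\K(u)$ to the solutions of the target.
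\end{problem}

For linear systems we refer to \cite{HL,GHMXZ} for recent advances. We take this viewpoint from the work of Boulard and Hayat \cite{BH} on parabolic systems, with which our construction shares two features. The first is to choose a target in which only a finite-dimensional block is reassigned, and to reach it by a triangular transformation. The second is to make the transformation an isomorphism on a whole scale of Sobolev spaces, so that the nonlinearity can be estimated in the original norms. In \cite{BH} the block consists of the low frequencies, and the outcome is local stabilization. Here we take a block of three vortices supported in $\omega$. Their dynamics can be assigned freely, for data of any size, and we use them as the clock and the memory of a controller.

We prove the following result (see Theorem \ref{thm:main} for the explicit version). We denote by $H^1_\sigma$ the divergence-free fields in $H^1$, with norm $\|\cdot\|_1$, and by $L^2_\omega$ the fields in $L^2$ which vanish outside $\omega$.

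\begin{thm}\label{thm:1}
For all $\lambda_0,T_0>0$ there is a $C^\infty$ map $\K:H^1_\sigma\to L^2_\omega$, Lipschitz on bounded sets and with $\K(\ub)=0$, such that the following holds. For every $u_0\in H^1_\sigma$, the system \eqref{eq:NS} with $f=\K(u)$ and $u(0)=u_0$ has a unique global strong solution, and
\begin{align}
\|u(t)-\ub\|_1&\le C(R)\,e^{-\lambda_0t}\|u_0-\ub\|_1&&\text{for $t\ge0$, if $\|u_0-\ub\|_1\le R$,}\label{eq:exp}\\
\|u(t)-\ub\|_1&\le e^{-\lambda_0t}&&\text{for $t\ge T_0$, whatever $u_0$.}\label{eq:unif}
\end{align}
\end{thm}

Since \eqref{eq:unif} is uniform in $u_0$, it can be combined with a local argument to reach the equilibrium exactly.

\begin{thm}\label{thm:2}
Let $h=0$ and $T_0>0$. There is a $T_0$-periodic feedback $f=\K(t,u)\in L^2_\omega$, measurable in $t$ and smooth in $u$, with $\K(t,0)=0$, such that:
\begin{itemize}
\item for all $t_0\in\R$ and $u_0\in H^1_\sigma$, the system \eqref{eq:NS} has a unique strong solution on $[t_0,+\infty)$ with $u(t_0)=u_0$, and $u(t)=0$ for $t\ge t_0+2T_0$;
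\item $\sup_{t\ge t_0}\|u(t)\|_1\to0$ as $\|u_0\|_1\to0$, uniformly in $t_0$.
\end{itemize}
\end{thm}

Compared with the results above, Theorem \ref{thm:1} is new in two respects.
\begin{itemize}
\item[--] The basin of attraction is the whole space, with no condition on $\omega$, $\nu$ or $\ub$. In dimension three, the feedback also makes every strong solution global.
\item[--] Unlike in \cite{Co99,Gl}, the equilibrium is not preserved by the flushing flow. That flow must be switched off at the right moment, and we do this by a smooth law without introducing a second equilibrium or a periodic orbit.
\end{itemize}

Several ingredients come from elsewhere. The flushing flow is that of the return method \cite{Co96,CF,FI}. Absorbing an actuated field into the unknown is a device of Agrachev and Sarychev \cite{AS}. Storing information in extra variables for the purpose of stabilization appears in \cite{Co94}. The local feedback comes from the classical frequency splitting \cite{Tr,BTr,BH}, and the local step of Theorem \ref{thm:2} is the argument of \cite{Xi}. We do not treat domains with walls, and our controls range in an infinite-dimensional space.

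Section \ref{sec:setting} sets up the notation and the two transformations. Section \ref{sec:main} states the $F$-equivalences and defines the feedback, and Section \ref{sec:app} gives examples. Theorem \ref{thm:1} is proved in Section \ref{sec:proofs} and Theorem \ref{thm:2} in Section \ref{sec:small}. The appendices contain the flushing flow and the local feedback.

\section{Settings and notations}\label{sec:setting}

\subsection{Functional setting}
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the product and the norm of $L^2$, and $\|\cdot\|_j$ for the norm of $H^j$, with $\|v\|_1^2=\|v\|^2+\|\nabla v\|^2$. The space $H^j_\sigma$ consists of the real divergence-free fields in $H^j$, with no condition on the mean. The orthogonal projection $\P$ onto $H^0_\sigma$ commutes with derivatives, and its kernel consists of the gradients. We set
\[
\curl v=(\partial_iv_j-\partial_jv_i)_{i<j},\qquad a\wedge v=(a_iv_j-a_jv_i)_{i<j},\qquad \cR(a,v)_j=\sum_ia_i(\partial_iv_j-\partial_jv_i).
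\]
For divergence-free fields, $\langle\curl v,\curl v'\rangle=-\langle v,\Delta v'\rangle$, and $\|v\|_{j+1}$ is equivalent to $\|v\|+\|\curl v\|_j$. The term $\cR(a,v)$ depends on $v$ only through $\curl v$. By the H\"older and Sobolev inequalities,
\begin{equation}\label{eq:R}
\|\cR(a,v)\|\le C\|a\|_{L^6}\|\nabla v\|_{L^3}\le C\|a\|_1\|v\|_1^{1/2}\|v\|_2^{1/2}.
\end{equation}
Since $(u\cdot\nabla)u-\cR(u,u)$ is a gradient, the closed loop reads
\begin{equation}\label{eq:closed}
\partial_tu=F(u)+\P\K(u),\qquad F(u)=\nu\Delta u-\P\cR(u,u)+\P h,\qquad F(\ub)=0 .
\end{equation}
A \emph{strong solution} belongs to $C(I;H^1_\sigma)\cap L^2(I;H^2_\sigma)\cap H^1(I;H^0_\sigma)$ for each compact interval $I$ on which it is defined. We call a map \emph{regular} if it is $C^\infty$ and if it is bounded on bounded sets, as well as each of its derivatives.

\begin{lem}\label{lem:lwp}
Let $\K:H^1_\sigma\to L^2_\omega$ be regular and $u_0\in H^1_\sigma$. Then \eqref{eq:closed} has a unique maximal strong solution on some $[0,t_*)$ with $u(0)=u_0$. If $t_*<\infty$, then $\|u(t)\|_1$ is unbounded on $[0,t_*)$.
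\end{lem}
\begin{proof}
Work in a ball of $C([0,t];H^1_\sigma)\cap L^2(0,t;H^2_\sigma)$, with $t\le1$. By \eqref{eq:R}, the maps $u\mapsto\cR(u,u)$ and $u\mapsto\K(u)$ are Lipschitz from this ball to $L^2(0,t;L^2)$, with constants $O(t^{1/4})$ and $O(t^{1/2})$. The energy estimate for the heat equation and the contraction principle give existence and uniqueness on an interval depending only on a bound for $\|u_0\|_1$.
\end{proof}

\subsection{Control setting}
Fix an open ball $B_0$ with $\overline{B_0}\subset\omega$. The next lemma, proved in Appendix \ref{app:flow}, provides a stirring flow which brings each particle into $\omega$ and then puts it back.

\begin{lem}\label{lem:flow}
There is a smooth $1$-periodic map $g$ from $\R$ to a finite-dimensional subspace of $C_c^\infty(\omega;\R^d)$, vanishing on $[0,1/2]$, with the following properties. Set $U(\theta)=\P g(\theta)$. For $a\in[0,1]$, let $\Phi_{\theta,a}$ be the flow of $aU$, with $\Phi_{0,a}=\id$.
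\begin{enumerate}
\item $U(\theta)=0$ on $B_0$ for all $\theta$, and $\Phi_{1,a}=\id$ for all $a$.
\item There are disjoint compact intervals $J_0,\dots,J_n\subset(1/2,1)$ with nonempty interiors, and diffeomorphisms $\psi_0=\id,\psi_1,\dots,\psi_n$, such that $\Phi_{\theta,1}=\psi_i$ for $\theta\in J_i$.
\item The sets $\psi_i^{-1}(\omega)$ cover $\T^d$.
\end{enumerate}
\end{lem}

Fix a partition of unity $0\le\chi_i\in C_c^\infty(\psi_i^{-1}(\omega))$ with $\chi_0=1$ on $B_0$. Fix smooth nondecreasing functions $\beta_i$ on $[0,1]$, going from $0$ to $1$, with $\beta_i'$ supported in $J_i$. Let $\eta:\R\to[0,1]$ be smooth, with $\eta=1$ on $(-\infty,1/2]$ and $\eta=0$ on $[1,+\infty)$. We define
\[
\alpha(s)=1-\eta(s/2),\qquad\gamma(s)=1-\eta(s/4),\qquad\mu(r)=\Lambda(1+r^2),
\]
where $\Lambda$ is a large constant, to be chosen last. Note that
\begin{equation}\label{eq:ag}
\alpha(s)=\gamma(s)=0\ \text{ if }s\le1,\qquad\alpha(s)=1\ \text{ if }\gamma(s)\ne0,\qquad\gamma(s)=1\ \text{ if }s\ge4 .
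\end{equation}

\subsection{Decomposition of the state}
Let $\phi_1,\phi_2,\phi_3\in C_c^\infty(B_0;\R^d)$ be divergence-free and orthonormal in $L^2$. Let $X$ be their orthogonal complement in $H^0_\sigma$, let $X^j=X\cap H^j$, and let
\[
\Pi v=\P v-\sum_j\langle v,\phi_j\rangle\phi_j
\]
be the orthogonal projection onto $X$. For $m=(\theta,r,s)\in\R^3$ we set
\[
m\cdot\phi=\theta\phi_1+r\phi_2+s\phi_3,\qquad G(m)=\alpha(s)\mu(r)g(\theta)+m\cdot\phi,\qquad e(m)=\P G(m).
\]
Since $U$ vanishes on $B_0$, we have $\langle e(m),\phi_j\rangle=m_j$. Hence every $u\in H^1_\sigma$ is written in a unique way as
\begin{equation}\label{eq:dec}
u=\ub+w+e(m),\qquad w\in X^1,\quad m\in\R^3,
\end{equation}
namely with $m_j=\langle u-\ub,\phi_j\rangle$. The triangular transformation $\mathcal T:u\mapsto(w,m)$ is regular from $H^1_\sigma$ onto $X^1\times\R^3$, and so is its inverse. We think of $\theta$ as a clock, of $r$ as a throttle and of $s$ as a switch.

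\subsection{Lagrangian transformation}
For a diffeomorphism $\Phi$, let $\Phi^*v=(D\Phi)^{\top}\,v\circ\Phi$ be the pull-back of $v$ seen as a one-form. It maps gradients to gradients, so that $\P\Phi^*\P=\P\Phi^*$. We also have $\curl\Phi^*v=\Phi^*\curl v$. On the right, $\Phi^*$ is the pull-back of two-forms, that is, composition with $\Phi$ followed by multiplication by a smooth invertible matrix.

For $\theta\in[0,1]$ and $s\in\R$ we set
\[
\Phi=\Phi_{\theta,\alpha(s)},\qquad p=1-\tfrac34\gamma(s)\sum_i\beta_i(\theta)\chi_i,\qquad Qv=\P\Phi^*v,\qquad Sv=\P(pv).
\]
The function $p$ takes its values in $[1/4,1]$ and is constant on $B_0$.

\begin{lem}\label{lem:iso}
The operators $Q$, $S$ and $T=S^{-1}Q$ are isomorphisms of $H^j_\sigma$ for $j=0,1,2$, with bounds uniform in $(\theta,s)$. Moreover
\begin{equation}\label{eq:curlT}
\curl Tv=p^{-1}\big(\Phi^*\curl v-\nabla p\wedge Tv\big).
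\end{equation}
\end{lem}
\begin{proof}
The inverse of $Q$ is $\P(\Phi^{-1})^*$. On $H^0_\sigma$ the operator $S$ is symmetric and bounded below by $1/4$, hence invertible. The identity $\curl Sz=p\curl z+\nabla p\wedge z$ shows, by induction on $j$, that $S^{-1}$ is bounded on $H^j_\sigma$. It also gives \eqref{eq:curlT}. The bounds are uniform because $(\theta,\alpha(s),\gamma(s))$ stays in a compact set.
\end{proof}

For $w\in X$ we define a new unknown and a damping force by
\begin{align}
Z(w,\theta,s)&=S^{-1}\big(Q(\ub+w)-\ub\big),\label{eq:Z}\\
k_1(w,\theta,s)&=(\Phi^{-1})^*\big(\partial_\theta p\;Z(w,\theta,s)\big).\label{eq:k1}
\end{align}
By \eqref{eq:ag} and Lemma \ref{lem:flow}, $\Phi=\psi_i$ whenever $\gamma(s)\beta_i'(\theta)\neq0$. Therefore
\[
k_1=-\tfrac34\gamma(s)\sum_i\beta_i'(\theta)\,(\psi_i^{-1})^*\Big(\chi_i\,S^{-1}\big(\P\psi_i^*(\ub+w)-\ub\big)\Big).
\]
This field is supported in $\omega$, it involves only fixed diffeomorphisms, and it vanishes for $\theta$ near $0$ and $1$. We extend it periodically in $\theta$ and obtain a regular map from $X^1\times\R^2$ to $L^2_\omega$.

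\section{Main results}\label{sec:main}

\subsection{$F$-equivalence results}
The first result says that the dynamics of $m$ can be chosen at will.

\begin{thm}[A controller inside the fluid]\label{thm:feq1}
Let $k:X^1\times\R^3\to L^2_\omega$ and $b:X^1\times\R^3\to\R^3$ be regular. There is a regular feedback $\K:H^1_\sigma\to L^2_\omega$, given by \eqref{eq:K} below, such that $\mathcal T$ maps the strong solutions of \eqref{eq:closed} to those of
\begin{equation}\label{eq:target}
\begin{cases}
\partial_tw=\Pi\big[F(\ub+w)-\alpha(s)\mu(r)\,\cR(U(\theta),\ub+w)+k(w,m)\big],\\
\dot m=b(w,m).
\end{cases}
\end{equation}
\end{thm}

When $\alpha(s)=0$, the drift of $w$ does not involve $m$, however large $m$ is. In that regime we use a local feedback, constructed in Appendix \ref{app:local}.

\begin{prop}[Local feedback]\label{prop:local}
Let $\lambda\ge1$. There are $K_0\in\mathcal L(X,L^2_\omega)$, a nonnegative symmetric operator $M\in\mathcal L(X)$ and $\delta\in(0,1]$ with the following property. Set $|w|^2=\|w\|_1^2+\langle Mw,w\rangle$. Every strong solution of
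\begin{equation}\label{eq:loc}
\partial_tw=\Pi\big[F(\ub+w)+K_0w\big]
\end{equation}
with $|w(t_0)|\le6\delta$ satisfies $|w(t)|\le e^{-\lambda(t-t_0)}|w(t_0)|$ for $t\ge t_0$.
\end{prop}

The norm $|\cdot|$ is equivalent to $\|\cdot\|_1$ on $X^1$. From now on we take
\begin{equation}\label{eq:k}
k(w,m)=K_0w+\mu(r)\,k_1(w,\theta,s).
\end{equation}
For an integer $j$, we call $\{j\le\theta\le j+\frac12\}$ the \emph{rest phase} and $\{j+\frac12\le\theta\le j+1\}$ the \emph{stirring phase} of the $j$-th cycle. In a rest phase $U$ and $k_1$ vanish, so $w$ solves \eqref{eq:loc}. The second $F$-equivalence deals with the stirring phase.

\begin{thm}[Removal of the stirring]\label{thm:feq2}
Let $(w,m)$ be a strong solution of \eqref{eq:target}, \eqref{eq:k} on a time interval where $\theta$ increases within $[j,j+1]$. Assume that, during the stirring phase, $\dot\theta=\mu(r)$ and the numbers $\alpha(s)$, $\gamma(s)$ are constant. Then $z=Z(w,\theta-j,s)$ takes its values in $X^1$ and solves
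\begin{equation}\label{eq:z}
\partial_tz=T\,\Pi\big[F(\ub+w)+K_0w\big].
\end{equation}
We have $z=w$ in the rest phase, and $w=(1-\frac34\gamma(s))z$ when $\theta=j+1$. Finally there is $C_1\geq1$, independent of $\Lambda$ and of the solution, such that
\begin{equation}\label{eq:zest}
C_1^{-1}\le\frac{1+|z|}{1+|w|}\le C_1,\qquad\frac{d}{dt}|z|^2\le C_1(1+|w|^4)(1+|z|^2).
\end{equation}
\end{thm}

\begin{remark}[Meaning of the target]
The speed $\mu(r)$ has disappeared from \eqref{eq:z}. If a cycle is run fast enough, $|z|$ hardly increases during it. With $\gamma(s)=1$, the cycle then divides $|w|$ by almost $4$. With any other value of $s$ it does almost no harm, and this is what allows a continuous switch.
\end{remark}

\subsection{Global stabilization results}
It remains to choose $b$. Let $\tau=16/\lambda$. Let $\zeta_0$ and $\kappa$ be smooth, nonnegative and $1$-periodic. On $[0,1]$ we require that $\zeta_0\le1$ be supported in $(0,\frac14)$ and equal to $1$ on $[\frac1{16},\frac3{16}]$, and that $\kappa$ be supported in $(\frac14,\frac12)$ with integral $2$. We set
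\begin{gather*}
\zeta=\zeta_0(\theta)\,\eta\Big(\frac{|w|}{6\delta}\Big),\qquad\Theta=(1-\zeta)\mu(r)+\frac\zeta\tau,\qquad\bar s=5\Big(1-\eta\Big(\frac{|w|}{2\delta}\Big)\Big),\\
\xi_1=\eta\Big(\frac{|w|}{\delta}\Big)\eta(s),\qquad\xi_2=\eta\Big(\frac{2|w|}{\delta}\Big)\eta(2s).
\end{gather*}
These functions are regular, since $\eta$ is constant near $0$. We define $b$ by
\begin{equation}\label{eq:b}
\begin{cases}
\dot\theta=(1-\xi_2)\,\Theta-\xi_2\,(\lambda\theta+\theta^3),\\
\dot r=(1-\xi_2)\,\Lambda(1+|w|^4)^2-\xi_2\,(\lambda r+r^3),\\
\dot s=-\Theta\,\kappa(\theta)(s-\bar s)^3-\xi_1\,(\lambda s+s^3).
\end{cases}
\end{equation}

\begin{thm}[Global stabilization]\label{thm:main}
Let $\lambda\ge1$, and let $\K$ be the feedback of Theorem \ref{thm:feq1} associated with \eqref{eq:k} and \eqref{eq:b}. If $\Lambda$ is large enough, then $\K(\ub)=0$, all strong solutions of \eqref{eq:closed} are global, and:
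\begin{enumerate}
\item solutions issued from a bounded subset of $H^1_\sigma$ remain in a bounded subset of $H^1_\sigma$;
\item $\|u(t)-\ub\|_1\le C_0\sqrt\lambda\,e^{-\lambda t}$ for $t\ge112/\lambda$, where $C_0$ depends only on $\phi_1,\phi_2,\phi_3$;
\item $\|u(t)-\ub\|_1\le Ce^{-\lambda t}\|u_0-\ub\|_1$ for $t\ge0$, if $\|u_0-\ub\|_1$ is small enough.
\end{enumerate}
\end{thm}

Theorem \ref{thm:1} follows. Take $\lambda\ge\max(1,\lambda_0,112/T_0)$ so large that $C_0\sqrt\lambda\,e^{-(\lambda-\lambda_0)T_0}\le1$. Then (2) gives \eqref{eq:unif}. The estimate \eqref{eq:exp} follows from (3) for small data, and from (1) and \eqref{eq:unif} for the others.

\begin{remark}[The clock is a line]
A clock turning on a circle in a plane would have a rest point inside the circle. Here $\theta$ ranges in $\R$ and increases until the fluid is captured. It is brought back to $0$ only inside an invariant region where $w$ no longer depends on it.
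\end{remark}

\section{Applications and examples}\label{sec:app}

\subsection{Kolmogorov flows}
On $\T^2$, the field $\ub=(a\sin Nx_2,0)$ is a steady state for the force $h=\nu N^2\ub$. For $N\ge2$ it is linearly unstable when $a/\nu$ is large \cite{MS}, and the global attractor is then not reduced to a point. Theorem \ref{thm:1} applies with no restriction on these parameters.

\begin{cor}
For all $a$, $N$, $\nu$ and every disc $\omega$, there is a smooth stationary feedback supported in $\omega$ under which every strong solution converges to the Kolmogorov flow, at any prescribed exponential rate.
\end{cor}

\subsection{Three-dimensional flows}
Take $d=3$, $h=0$ and $\ub=0$. The feedback is Lipschitz on bounded sets and vanishes at $0$, so \eqref{eq:exp} also bounds the control.

\begin{cor}
For every ball $\omega\subset\T^3$ and every $\lambda_0>0$, there is a smooth stationary feedback supported in $\omega$ such that each $u_0\in H^1_\sigma$ generates a global strong solution, with $\|u(t)\|_1+\|f(t)\|\le C(\|u_0\|_1)\,e^{-\lambda_0t}$.
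\end{cor}

This says nothing about the regularity of the uncontrolled equation. The control can be very large during the transient.

\section{Main proofs}\label{sec:proofs}

\subsection{Proof strategy}
The proof of Theorem \ref{thm:main} has three parts.
\begin{enumerate}
\item A field $\P G$ with $G$ supported in $\omega$ has its vorticity in $\omega$. Adding it to the velocity creates one transport term, together with terms which the control can cancel. This gives Theorem \ref{thm:feq1}.
\item In the frame of the stirring flow the transport term disappears, and the control region sweeps the torus. This gives Theorem \ref{thm:feq2}.
\item We follow the controller cycle by cycle, and we show that it reaches an invariant region in a time independent of the initial state.
\end{enumerate}
Throughout this section, constants $c,C>0$ may depend on $\nu$, $\omega$, $\ub$ and $\lambda$, but not on $\Lambda$ or on the solution.

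\subsection{Proof of Theorem \ref{thm:feq1}}
Write $y=\ub+w$ and $E=\alpha(s)\mu(r)U(\theta)$, so that $u=y+e$ and $e=E+m\cdot\phi$. As $e=\P G$, we have $\curl e=\curl G$ and $\Delta e=\P\Delta G$. From $\cR(u,u)=\cR(y,y)+\cR(e,y)+\cR(u,e)$ we obtain
\[
F(u)=F(y)-\P\cR(E,y)+\P\big[\nu\Delta G-\cR(u,G)-\cR(m\cdot\phi,y)\big].
\]
The last bracket is supported in $\omega$. Let $V=F(y)-\P\cR(E,y)+\P k$ and define
\begin{equation}\label{eq:K}
\K(u)=k+DG(m)\,b-\nu\Delta G+\cR(u,G)+\cR(m\cdot\phi,y)-\sum_j\langle V,\phi_j\rangle\phi_j .
\end{equation}
Each term is supported in $\omega$. The numbers $\langle V,\phi_j\rangle$ are regular functions of $u\in H^1_\sigma$, because $\langle\Delta y,\phi_j\rangle=\langle y,\Delta\phi_j\rangle$ and $\cR$ is bounded from $H^1\times H^1$ to $L^1$. The other terms contain at most one derivative of $u$, multiplied by a smooth field. Hence $\K:H^1_\sigma\to L^2_\omega$ is regular. By construction,
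\[
F(u)+\P\K(u)=\Pi V+De(m)\,b .
\]
Let $u$ solve \eqref{eq:closed}. Since $\langle e(m),\phi_j\rangle=m_j$, the product with $\phi_j$ gives $\dot m_j=b_j$. Then $\partial_tw=\partial_tu-De(m)\dot m=\Pi V$, which is \eqref{eq:target}. The converse follows from the same identity. \qed

\subsection{Proof of Theorem \ref{thm:feq2}}
We may assume $j=0$, and we again write $y=\ub+w$.

\subsubsection{The equation for $z$}
On $B_0$ the map $\Phi$ is the identity and $p$ is constant. Therefore
\[
p|_{B_0}\langle z,\phi_i\rangle=\langle Sz,\phi_i\rangle=\langle Qy-\ub,\phi_i\rangle=\langle w,\phi_i\rangle=0,
\]
so $z\in X^1$. On $B_0$, the field $k_1$ is a constant multiple of $z$ and $\cR(U,y)$ vanishes. Both fields are thus orthogonal to the $\phi_i$, and \eqref{eq:target} becomes
\begin{equation}\label{eq:w}
\partial_tw=\Pi\big[F(y)+K_0w\big]+\mu(r)\,\P\big[k_1-\alpha(s)\cR(U,y)\big].
\end{equation}
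In the rest phase $\Phi=\id$ and $p=1$, so $z=w$ and \eqref{eq:z} holds.

In the stirring phase we use the formula for the Lie derivative of a one-form,
\[
\partial_\theta(\Phi^*v)=\alpha(s)\,\Phi^*\big[\cR(U,v)+\nabla(U\cdot v)\big].
\]
As $\dot\theta=\mu(r)$ and $\alpha(s)$ is constant, it gives, together with \eqref{eq:w} and \eqref{eq:k1},
\[
\partial_t(Qy)=\mu(r)\alpha(s)\,Q\cR(U,y)+Q\,\partial_tw=Q\,\Pi\big[F(y)+K_0w\big]+\mu(r)\,\P(\partial_\theta p\;z).
\]
On the other hand $Qy-\ub=Sz$ and $\gamma(s)$ is constant, so that
\[
\partial_t(Qy)=S\,\partial_tz+\mu(r)\,\P(\partial_\theta p\;z).
\]
Comparing the two expressions proves \eqref{eq:z}. At $\theta=1$ we have $\Phi=\id$ and $p=1-\frac34\gamma(s)$, which gives $w=(1-\frac34\gamma(s))z$.

Finally $z=Tw+z^0$, where $z^0=S^{-1}(Q\ub-\ub)$ is uniformly bounded in $H^2$. By Lemma \ref{lem:iso}, this gives the first part of \eqref{eq:zest}. Together with \eqref{eq:z}, it also shows that $z$ has the regularity of a strong solution.

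\subsubsection{Viscosity remains dissipative}
We claim that
\begin{equation}\label{eq:gard}
\langle T\Delta w,-\Delta Tw\rangle\le-c\|w\|_2^2+C\|w\|_1^2\qquad\text{for all }w\in H^2_\sigma .
\end{equation}
By density we may take $w$ smooth. Let $\Omega=\curl w$. The left-hand side equals $\langle\curl T\Delta w,\curl Tw\rangle$, and by \eqref{eq:curlT} this is
\[
\langle p^{-1}\Phi^*\Delta\Omega,\,p^{-1}\Phi^*\Omega\rangle-\langle p^{-1}\Phi^*\Delta\Omega,\,p^{-1}\nabla p\wedge Tw\rangle-\langle p^{-1}\nabla p\wedge T\Delta w,\,\curl Tw\rangle .
\]
We estimate the second term in $H^{-1}\times H^1$ and the third in $L^2\times L^2$. By Lemma \ref{lem:iso}, both are at most $C\|w\|_2\|w\|_1$ in absolute value. After a change of variables, the first term is $\int\Delta\Omega\cdot\mathsf N\,\Omega$, where $\mathsf N$ is a smooth field of uniformly positive symmetric matrices. Integrating by parts, we bound it by $-c\|\nabla\Omega\|^2+C\|\nabla\Omega\|\|\Omega\|$. Since $\|w\|_2\le C(\|\nabla\Omega\|+\|w\|_1)$, Young's inequality gives \eqref{eq:gard}.

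\subsubsection{The energy estimate}
Since $F(\ub)=0$, the estimate \eqref{eq:R} gives
\begin{equation}\label{eq:N}
\Pi\big[F(y)+K_0w\big]=\nu\Delta w+\mathcal N,\qquad\|\mathcal N\|\le C\|w\|_1+C\|w\|_1^{3/2}\|w\|_2^{1/2}.
\end{equation}
Here we used that $\Pi\Delta w-\Delta w=-\sum_j\langle w,\Delta\phi_j\rangle\phi_j$ is of order zero. By \eqref{eq:z} and \eqref{eq:gard},
\begin{align*}
\frac12\frac d{dt}|z|^2&=\langle\nu T\Delta w+T\mathcal N,\;z+Mz-\Delta z^0-\Delta Tw\rangle\\
&\le-c\|w\|_2^2+C\|w\|_1^2+C\|w\|_2(1+\|w\|_1)+C\|\mathcal N\|(1+\|w\|_2)\\
&\le C(1+\|w\|_1^6).
\end{align*}
With the first part of \eqref{eq:zest}, this proves the second part. \qed

\subsection{Proof of Theorem \ref{thm:main}}
At $u=\ub$ we have $w=0$, $m=0$ and $\xi_2=1$. All the terms of \eqref{eq:K} vanish there, so $\K(\ub)=0$. We require
\begin{equation}\label{eq:Lambda}
\Lambda\ge1/\tau,\qquad e^{3C_1/\Lambda}\le1+\delta^2/100,
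\end{equation}
and one more lower bound on $\Lambda$ in \S\ref{sss:capture}. In particular $1/\tau\le\Theta\le\mu(r)$.

Let $u$ be a maximal solution on $[0,t_*)$, and let $(w,m)=\mathcal T(u)$. From \eqref{eq:b} and $0\le\bar s\le5$ we get
\begin{equation}\label{eq:mbound}
\frac d{dt}|r|\le\Lambda(1+|w|^4)^2,\qquad\frac d{dt}|\theta|\le\mu(r),\qquad|s|\le\max(|s(0)|,5).
\end{equation}
Thus, on a bounded time interval, a bound on $w$ yields a bound on $m$, and hence on $u$. We introduce the closed set
\[
\mathcal W=\{(w,m):\ |w|\le\delta/2,\ s\le1/2\}.
\]
Let $t_c$ be the first time at which the solution belongs to $\mathcal W$, with $t_c=t_*$ if there is none.

\subsubsection{The controller outside $\mathcal W$}
On $[0,t_c)$ we have $\xi_2=0$. So $\dot\theta=\Theta\ge1/\tau$, and \emph{each cycle lasts at most $\tau$}. We record three facts, valid on $[0,t_c)$.

\smallskip
\noindent\emph{(a) Theorem \ref{thm:feq2} applies in every cycle.} In a stirring phase $\zeta=\kappa=0$. Hence $\dot\theta=\mu(r)$ and $\dot s=-\xi_1(\lambda s+s^3)$. If $s\ge1$, then $\xi_1=0$ and $s$ is constant. If $s<1$, then $s$ can only move towards $0$, and $\alpha(s)=\gamma(s)=0$ throughout the phase.

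\smallskip
\noindent\emph{(b) The switch is set in the window $j+\frac14\le\theta\le j+\frac12$.} If $|w|\ge2\delta$ on the whole window, then $\xi_1=0$ and $ds/d\theta=-\kappa(s-5)^3$. As $\int\kappa=2$, we get $|s-5|\le1/2$ at the end of the window, whatever the initial value of $s$. So $\gamma(s)=1$ in the next stirring phase. If $|w|\le\delta$ on the whole window, then $\bar s=0$ and $d(s^2)/d\theta\le-2\kappa s^4$. So $|s|\le1/2$ at the end of the window.

\smallskip
\noindent\emph{(c) The clock outruns the nonlinearity.} Let $[t,t']$ be contained in one cycle, with $\zeta=0$ on $[t,t']$. Set $\rho=1+|w|^4$. On this interval $\dot\theta=\Lambda(1+r^2)$ and $\dot r=\Lambda\rho^2$, so that
\[
2\Lambda\rho\le\Lambda(1+r^2)+\frac{\Lambda\rho^2}{1+r^2}=\frac d{dt}\big(\theta+\arctan r\big).
\]
Integrating, we find
\begin{equation}\label{eq:rho}
\int_t^{t'}(1+|w|^4)\le\frac{1+\pi}{2\Lambda}\le\frac3\Lambda .
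\end{equation}
By \eqref{eq:zest}, Gr\"onwall's lemma and \eqref{eq:Lambda}, we have $1+|z(t')|^2\le(1+\delta^2/100)(1+|z(t)|^2)$. Therefore
\begin{equation}\label{eq:G}
|z(t')|\le\tfrac{11}{10}|z(t)|+\tfrac1{10}\delta .
\end{equation}

\subsubsection{Effect of one cycle}
Consider a cycle, complete or not, followed from a time $t^0$. In the rest phase, \eqref{eq:G} applies as long as $|w|>6\delta$. Once $|w|\le6\delta$, Proposition \ref{prop:local} shows that $|w|$ is nonincreasing until the end of the rest phase. In the stirring phase \eqref{eq:G} applies again. With \eqref{eq:zest}, this gives
\begin{equation}\label{eq:crude}
1+|w(t)|\le C(1+|w(t^0)|)\qquad\text{during the cycle.}
\end{equation}

Let $t_j$ be the time at which $\theta=j$, and let $N_j=|w(t_j)|$. A complete cycle $[t_j,t_{j+1}]\subset[0,t_c)$ is of \emph{type I} if $|w|>6\delta$ during its whole rest phase, and of \emph{type II} otherwise.

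\smallskip
\noindent\emph{Type I.} Here $\zeta=0$ during the whole cycle, and $\gamma(s)=1$ in the stirring phase by (b). By \eqref{eq:G} and $N_j>6\delta$,
\begin{equation}\label{eq:I}
N_{j+1}=\tfrac14|z(t_{j+1})|\le\tfrac14\big(\tfrac{11}{10}N_j+\tfrac1{10}\delta\big)\le\tfrac13N_j .
\end{equation}
Moreover \eqref{eq:G} and \eqref{eq:zest} give $N_{j+1}\le2C_1(1+|w(t)|)$ for every $t$ in the cycle. Inserting this in \eqref{eq:rho}, we obtain
\begin{equation}\label{eq:dur}
(t_{j+1}-t_j)\,N_{j+1}^4\le C/\Lambda .
\end{equation}

\smallskip
\noindent\emph{Type II.} Here $|w|\le6\delta$ at the end of the rest phase. If $|w|\ge2\delta$ on the window of (b), then $\gamma(s)=1$, and \eqref{eq:G} in the stirring phase gives $N_{j+1}\le\frac14\cdot\frac{67}{10}\delta$. Otherwise $|w|\le2\delta$ at the end of the rest phase, and $N_{j+1}\le|z(t_{j+1})|\le\frac{23}{10}\delta$, whatever $s$. In both cases
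\begin{equation}\label{eq:II}
N_{j+1}\le3\delta .
\end{equation}

\subsubsection{Capture in uniform time}\label{sss:capture}
Suppose that $N_j\le3\delta$. We claim that the rest phase of the $j$-th cycle is not completed within $[0,t_c)$. Assume that it is. Then $|w|\le3\delta$ during that phase, so $\zeta=\zeta_0(\theta)$. The clock crosses $[j+\frac1{16},j+\frac3{16}]$ at speed $1/\tau$, which takes the time $\tau/8=2/\lambda$. By Proposition \ref{prop:local},
\[
|w|\le3\delta e^{-2}<\delta/2\qquad\text{on the window of (b).}
\]
Hence $|s|\le1/2$ at the end of this window, and the solution is in $\mathcal W$. This contradicts the definition of $t_c$ and proves the claim.

By \eqref{eq:II} and the claim, a cycle of type II is never followed by a complete cycle in $[0,t_c)$. By \eqref{eq:I}, there are finitely many cycles of type I. Consider all the complete cycles except the last two. Each of them is of type I and is followed by a cycle of type I. The corresponding numbers $N_{j+1}$ exceed $6\delta$, and they are divided by at least $3$ at each step. By \eqref{eq:dur}, the total duration of these cycles is at most $C/(\Lambda\delta^4)$. We take $\Lambda$ so large that this is at most $\tau$.

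There remain at most two complete cycles and two incomplete ones, so
\[
t_c\le5\tau .
\]
Moreover \eqref{eq:crude}, \eqref{eq:I} and \eqref{eq:II} show that $1+|w(t)|\le C(1+|w(0)|)$ on $[0,t_c)$. By \eqref{eq:mbound}, $\|u\|_1$ is bounded on $[0,t_c)$ in terms of $\|u_0\|_1$ and of the fixed parameters. Lemma \ref{lem:lwp} then shows that $t_c<t_*$. The solution does enter $\mathcal W$.

\subsubsection{Last step}
On the neighbourhood $\{|w|<\delta,\ s<1\}$ of $\mathcal W$ we have $\alpha(s)=\gamma(s)=\bar s=0$. There $w$ solves \eqref{eq:loc} and $s$ moves towards $0$, so $\mathcal W$ is forward invariant. In $\mathcal W$ we also have $\xi_1=1$. Hence, for $t\ge t_c$,
\[
|w(t)|\le e^{-\lambda(t-t_c)}|w(t_c)|,\qquad\frac d{dt}s^2\le-2\lambda s^2-2s^4 .
\]
By \eqref{eq:mbound} and Lemma \ref{lem:lwp}, the solution is global. From the time $t_c+\tau\le6\tau$ on, we have $|w|\le\delta/4$ and $s\le1/4$, so $\xi_2=1$. Each coordinate of $m$ then satisfies
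\begin{equation}\label{eq:cubic}
\frac d{dt}m_j^2\le-2\lambda m_j^2-2m_j^4 .
\end{equation}
Together with \eqref{eq:mbound} on $[0,t_c+\tau]$, this proves (1).

Integrating \eqref{eq:cubic}, we get $m_j(t)^2\le\lambda/(e^{2\lambda(t-6\tau)}-1)$ for $t>6\tau$, whatever the initial value. In $\mathcal W$ the decomposition \eqref{eq:dec} reduces to $u-\ub=w+m\cdot\phi$. Since $\lambda\tau=16$, we find for $t\ge7\tau=112/\lambda$ that
\[
\|u(t)-\ub\|_1\le e^{96}\Big(1+2\sum_j\|\phi_j\|_1\Big)\sqrt\lambda\,e^{-\lambda t},
\]
which is (2). If $\|u_0-\ub\|_1$ is small, then $|w|\le\delta/4$ and $s\le1/4$ at $t=0$, hence at all times. So $|w|$ and $|m_j|$ decay at the rate $\lambda$ from the start, which is (3). \qed

\section{Small-time global stabilization}\label{sec:small}

We now prove Theorem \ref{thm:2}. Here $h=0$ and $\ub=0$, and the constants in the next lemma depend only on $\nu$ and $\omega$. For $\ell\ge1$, let $P_\ell$ be the projection onto the Fourier modes $e^{in\cdot x}$ with $\nu|n|^2\le\ell$. We use the spectral inequality \cite{JL}: there is $C_\omega>0$ such that
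\[
\|v\|^2\le e^{C_\omega\sqrt\ell}\,\|v\|_{L^2(\omega)}^2\qquad\text{whenever }v=P_\ell v .
\]
The following lemma adapts \cite{Xi} to the torus and to the $H^1$ norm.

\begin{lem}\label{lem:xiang}
Let $\Gamma_\ell=\ell e^{C_\omega\sqrt\ell}$. There is $C_2\ge1$ such that, for all $\ell\ge1$ and with $a=C_2\sqrt\ell$, we have $\Gamma_\ell\le e^a$, and the solutions of \eqref{eq:NS} with $f=-\Gamma_\ell\mathbf 1_\omega P_\ell u$ and $\|u(0)\|_1\le e^{-a}$ are global and satisfy
\[
\|u(t)\|_1\le e^{a-\ell t/2}\|u(0)\|_1 .
\]
\end{lem}
\begin{proof}
Let $u_L=P_\ell u$, $u_H=u-u_L$ and $M_\ell=(1+4/\nu)\Gamma_\ell^2$. Set
\[
\mathcal V=M_\ell\|u_L\|^2+\|\nabla u_H\|^2,\qquad\mathcal D=M_\ell\ell\|u_L\|^2+\nu\|\Delta u_H\|^2 .
\]
Then $\frac12\|u\|_1^2\le\mathcal V\le M_\ell\|u\|_1^2$, $\mathcal D\ge\ell\mathcal V$ and $\|u\|_2^2\le C\mathcal D$. By the spectral inequality and \eqref{eq:R},
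\begin{align*}
\dot{\mathcal V}&\le-2\mathcal D+2\Gamma_\ell\|u_L\|\|\Delta u_H\|+2\big(M_\ell\|u_L\|+\|\Delta u_H\|\big)\|\cR(u,u)\|\\
&\le-\big(\tfrac32-C\sqrt{M_\ell\mathcal V}\big)\mathcal D .
\end{align*}
If $2CM_\ell\|u(0)\|_1\le1$, it follows that $\mathcal V(t)\le e^{-\ell t}\mathcal V(0)$. It suffices to choose $C_2$ such that $\Gamma_\ell$, $\sqrt{2M_\ell}$ and $2CM_\ell$ are at most $e^{C_2\sqrt\ell}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Split $[T_0/2,T_0)$ into consecutive intervals $I_n$ of length $2^{-n-1}T_0$, $n\ge1$. Let $\ell_n=4^n\ell_0$ with $\sqrt{\ell_0}=\max(1,20C_2/T_0)$, and let $a_n=C_2\sqrt{\ell_n}$. Then $a_{n+1}=2a_n$ and $\ell_n|I_n|/2\ge5a_n$. Define
\[
\K_n(u)=-\eta\big(e^{2a_n}\|u\|_1\big)\,\Gamma_{\ell_n}\mathbf 1_\omega P_{\ell_n}u,\qquad\text{so that}\qquad\|\K_n(u)\|\le\min\big(e^{a_n}\|u\|_1,\,e^{-a_n}\big).
\]
Let $\K$ be given by Theorem \ref{thm:1} for the time $T_0/2$ and the rate $\lambda_0=8a_1/T_0$. We set
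\[
\K(t,u)=\K(u)\ \text{ on }[0,T_0/2),\qquad\K(t,u)=\big(1-\eta(\|u\|_1)\big)\K(u)+\K_n(u)\ \text{ on }I_n,
\]
and we extend this law periodically.

\smallskip
\noindent\emph{Well-posedness.} Lemma \ref{lem:lwp} applies on each of these intervals. At all times, $\K(t,u)=\K(u)$ when $\|u\|_1\ge1$. Applying \eqref{eq:exp} from the last time at which $\|u\|_1\le1$, or from $t_0$ if there is none, we bound $\|u(t)\|_1$ in terms of $\|u_0\|_1$. The force is then bounded in $L^2$. By \eqref{eq:R} and the energy estimate, $u\in L^2(H^2)$ and $\partial_tu\in L^2(L^2)$ up to the end of each period. So $u$ extends continuously in $H^1$ to that time, and the solution is global and unique.

\smallskip
\noindent\emph{Extinction.} Consider a full period, say $[0,T_0]$. By \eqref{eq:unif}, $\|u(T_0/2)\|_1\le e^{-4a_1}$. Suppose that $\|u\|_1\le e^{-4a_n}$ at the start of $I_n$. The solution of Lemma \ref{lem:xiang} with $\ell=\ell_n$ then satisfies $\|u\|_1\le e^{-3a_n}$ on $I_n$. Both cut-offs equal $1$ along it, so it is our solution. At the end of $I_n$ it satisfies $\|u\|_1\le e^{-8a_n}=e^{-4a_{n+1}}$. By induction $u(T_0)=0$, and $u$ vanishes afterwards. Every interval of length $2T_0$ contains a full period.

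\smallskip
\noindent\emph{Stability.} In view of the extinction, it suffices to show that small data stay small until the end of the current half-period. On $[0,T_0/2]$ this is \eqref{eq:exp}. On $I_n$, as long as $\|u\|_1\le1/2$, the energy estimate gives
\[
\frac d{dt}\|u\|_1^2\le C\|u\|_1^2+C\|\K_n(u)\|^2 .
\]
Fix $n_0$. On $I_1\cup\dots\cup I_{n_0}$ we use $\|\K_n(u)\|\le e^{a_{n_0}}\|u\|_1$, and afterwards $\|\K_n(u)\|\le e^{-a_{n_0}}$. This yields $\|u(t)\|_1\le C(n_0)\|u_0\|_1+Ce^{-a_{n_0}}$, where the last constant is independent of $n_0$. We conclude by taking first $n_0$ large and then $u_0$ small.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:flow}}\label{app:flow}

Let $B_1$ be an open ball with $\overline{B_0}\subset B_1$ and $\overline{B_1}\subset\omega$. The open set $O=\T^d\setminus\overline{B_1}$ is connected and meets $\omega$. Consider the vector space
\[
\mathcal E=\{\P g:\ g\in C_c^\infty(\omega;\R^d),\ \P g=0\text{ on }B_0\}.
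\]

\emph{The values of $\mathcal E$ at any $x\in O$ fill $\R^d$.} Suppose that $\xi\in\R^d$ is orthogonal to $(\P g)(x)$ for all $g\in C_c^\infty(B_0;\R^d)$. Then the distribution $\P(\xi\delta_x)$ vanishes on $B_0$. It is harmonic on the connected set $\T^d\setminus\{x\}$, so it is supported at $x$. Up to the factor $e^{-in\cdot x}$, its Fourier coefficients are therefore polynomial in $n$. They equal $\xi-(\xi\cdot n)n/|n|^2$ for $n\ne0$, and $\xi$ for $n=0$. Being bounded they are constant, which forces $\xi=0$. So the vectors $(\P g)(x)$ fill $\R^d$.

It remains to make $\P g$ vanish on $B_0$. By the Poincar\'e lemma, on $B_1$ this field is $\nabla\times A$ (or $\nabla^\perp A$ if $d=2$) for a smooth $A$. Multiply $A$ by a function of $C_c^\infty(B_1)$ equal to $1$ on $B_0$. This gives a divergence-free field $g'$, supported in $B_1$ and equal to $\P g$ on $B_0$. Then $\P(g-g')=\P g-g'$ belongs to $\mathcal E$ and has the same value as $\P g$ at $x$.

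\emph{Every point can be sent into $\omega$.} Let $\mathcal G$ be the group generated by the time-one maps of the fields of $\mathcal E$. By the previous step and the inverse function theorem, the orbit of each point of $O$ contains a neighbourhood of that point. As $O$ is connected, it lies in one orbit, and this orbit meets $\omega$. The points outside $O$ are already in $\omega$. By compactness there are $\psi_0=\id,\psi_1,\dots,\psi_n\in\mathcal G$ such that the sets $\psi_i^{-1}(\omega)$ cover $\T^d$.

\emph{Construction of $U$.} Divide $(1/2,1)$ into $n+1$ intervals. Write $\psi_i=\exp(e_l)\circ\dots\circ\exp(e_1)$ with $e_1,\dots,e_l\in\mathcal E$. On the $i$-th interval, let $U$ run through
\[
e_1,\ \dots,\ e_l,\ 0,\ -e_l,\ \dots,\ -e_1,
\]
each field being multiplied by a smooth function of $\theta$ of integral $1$, these functions having disjoint supports. Take for $J_i$ a compact interval inside the pause in the middle. For every $a$, the second half undoes the flow of $aU$ produced by the first half. All the properties follow. \qed

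\section{Proof of Proposition \ref{prop:local}}\label{app:local}

\emph{The linear operator.} On $X$, with domain $X^2$, let
\[
\mathcal Aw=\Pi\big[\nu\Delta w-(\ub\cdot\nabla)w-(w\cdot\nabla)\ub\big].
\]
Then \eqref{eq:loc} reads $\partial_tw=(\mathcal A+\Pi K_0)w-\Pi\cR(w,w)$. The operator $-\Pi\Delta$ is self-adjoint on $X$, being associated with the form $\|\nabla w\|^2$ on $X^1$, and $\mathcal A$ is a first-order perturbation of $\nu\Pi\Delta$. So $\mathcal A$ has compact resolvent and generates an analytic semigroup.

\emph{No eigenvector of $\mathcal A^*$ vanishes on $\omega$.} Such an eigenvector $\xi$ is smooth, and it solves
\[
\nu\Delta\xi+(\ub\cdot\nabla)\xi-\sum_i\xi_i\nabla\ub_i+\nabla q=\sigma\xi+\sum_jc_j\phi_j
\]
for some $q$ and some complex numbers $\sigma$, $c_j$. Taking the curl on $B_0$, where $\xi=0$, we see that $\sum_jc_j\phi_j$ is curl-free on $B_0$, hence everywhere. We then take the curl on $\T^d$, and recall that $\Delta\xi$ is a combination of derivatives of $\curl\xi$. The pair $Y=(\xi,\curl\xi)$ thus satisfies $|\Delta Y|\le C(|Y|+|\nabla Y|)$ pointwise. By Aronszajn's theorem \cite{Ar}, a smooth vector-valued solution of this inequality on a connected manifold which vanishes on an open set is zero. Hence $\xi=0$.

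\emph{The low-frequency feedback.} Let $P_L$ be the spectral projection of $\mathcal A$ associated with its finitely many eigenvalues of real part at least $-\lambda$, and let $L$ be its range. By the previous step and the Hautus test, the finite-dimensional system $\dot x=\mathcal Ax+P_L\Pi f$ on $L$, with $f\in L^2_\omega$, is controllable. By the pole shifting theorem, some $K_L\in\mathcal L(L,L^2_\omega)$ moves its eigenvalues to real parts less than $-\lambda$. Set $K_0=K_LP_L$ and $\mathcal A_0=\mathcal A+\Pi K_0$. This operator is block triangular in $L\oplus\ker P_L$, and its second diagonal block is that of $\mathcal A$. Its semigroup is analytic, and so has a growth bound less than $-\lambda$.

\emph{The norm.} For a solution of \eqref{eq:loc}, the decomposition \eqref{eq:N} and the inequality $\|w\|_1^2\le C\|w\|\|w\|_2$ give
\[
\frac d{dt}\|w\|_1^2+2\lambda\|w\|_1^2\le-c\|w\|_2^2+C_3\|w\|^2+C\|w\|_1\|w\|_2^2 .
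\]
Let $M=C_3\int_0^\infty e^{2\lambda t}e^{t\mathcal A_0^*}e^{t\mathcal A_0}\,dt$. For $w\in X^2$ we have
\[
2\langle M\mathcal A_0w,w\rangle=-2\lambda\langle Mw,w\rangle-C_3\|w\|^2 .
\]
Using \eqref{eq:R} once more, we obtain
\[
\frac d{dt}|w|^2+2\lambda|w|^2\le(-c+C_4|w|)\,\|w\|_2^2 .
\]
The proposition follows with $\delta=\min\big(1,c/(7C_4)\big)$. \qed

\end{document}
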